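\documentclass[11pt]{amsart}
\usepackage{a4wide,enumerate,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{remark}[Th]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CE{{\mathcal E}}
\def\CL{{\mathcal L}}
\def\CO{{\mathcal O}}
\def\CT{{\mathcal T}}
\def\CV{{\mathcal V}}
\def\sA{{\mathsf A}}
\def\sB{{\mathsf B}}
\def\sC{{\mathsf C}}
\def\sD{{\mathsf D}}
\def\sL{{\mathsf L}}
\def\sM{{\mathsf M}}
\def\sS{{\mathsf S}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title[Spectral clusters of maximal growth]{Spectral Clusters of Maximal Growth at and below the Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

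\begin{abstract}
We determine when Sogge's $L^p$ estimates on a closed Riemannian manifold are saturated by spectral clusters of shrinking width, for $p$ up to the critical exponent $p_c$. For $2<p<p_c$, this happens if and only if there is a linearly stable closed geodesic. For $p=p_c$, there are two further possibilities and no others: a closed geodesic which is stable about a focal point, and saturation of the $L^\infty$ estimate. We also obtain a logarithmic improvement at the critical exponent, under dynamical assumptions which allow conjugate points.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\geq2$, and let
\[
P=\sqrt{-\Delta_g},\qquad \Pi_{\lambda,\delta}={\bf 1}_{[\lambda,\lambda+\delta]}(P).
\]
The functions in the range of $\Pi_{\lambda,\delta}$ are called spectral clusters of width $\delta$. Sogge \cite{So88} has proved that, for $\lambda\geq 1$ and with $p_c=\frac{2(n+1)}{n-1}$,
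\begin{equation}\label{sogge}
\|\Pi_{\lambda,1}\|_{L^2\to L^p}\leq C\lambda^{\sigma(p)},\qquad
\sigma(p)=\begin{cases}\frac{n-1}2\big(\frac12-\frac1p\big),&2\leq p\leq p_c,\\[2pt] \frac{n-1}2-\frac np,&p_c\leq p\leq\infty.\end{cases}
\end{equation}
This is sharp on every manifold. The geodesic flow only enters when the width shrinks.

\begin{Def}\sl
For $2<p\leq\infty$, we say that $M$ has maximal $L^p$ growth if
\[
G_p:=\lim_{\delta\to0}\ \limsup_{\lambda\to\infty}\ \lambda^{-\sigma(p)}\|\Pi_{\lambda,\delta}\|_{L^2\to L^p}>0 .
\]
\end{Def}

Equivalently, there are $\lambda_j\to\infty$, $\delta_j\to0$ and $L^2$-normalized $u_j=\Pi_{\lambda_j,\delta_j}u_j$ such that $\|u_j\|_{L^p}\geq c\lambda_j^{\sigma(p)}$. When $G_p=0$, the normalized eigenfunctions are $o(\lambda^{\sigma(p)})$ in $L^p$. The problem of describing the manifolds of maximal growth by their geodesics goes back to Sogge and Zelditch \cite{SZ02}.

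Most is known for $p>p_c$. In that range, $G_p>0$ is equivalent to $G_\infty>0$ by the H\"older and Bernstein inequalities. It is proved in \cite{SZ02} that $G_\infty=0$ if, at every point, the directions of the geodesic loops have measure zero. Sogge, Toth and Zelditch \cite{STZ} have weakened this hypothesis. For analytic metrics, Sogge and Zelditch \cite{SZ16} have found a necessary and sufficient condition: there must be a self-focal point whose first return map preserves a finite, nonzero, absolutely continuous measure. Logarithmic improvements are due to B\'erard \cite{Be} and to Hassell and Tacy \cite{HT} in nonpositive curvature, and to Canzani and Galkowski \cite{CG} under an assumption which excludes conjugate points of maximal multiplicity.

For $2<p<p_c$, the works of Bourgain \cite{Bo}, Sogge \cite{So11}, and Blair and Sogge \cite{BS15} show that saturation of \eqref{sogge} amounts to concentration of mass in geodesic tubes of radius $\lambda^{-1/2}$. This is a criterion on the functions, and it leaves open which flows permit such a concentration. The Gaussian beams along elliptic closed geodesics are the classical examples (see Ralston \cite{Ra}). In the other direction, Blair \cite{Bl} has recently given dynamical conditions, covering partially hyperbolic flows, which are sufficient for a logarithmic gain in this range.

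A gain at $p_c$ implies a gain for every $p>2$. In nonpositive curvature, such gains have been established by Sogge \cite{So17}, by Blair and Sogge \cite{BS19}, and in sharp form by Huang and Sogge \cite{HS}. Zhang \cite{Zh} has obtained sharp logarithmic improvements on manifolds without conjugate points, and also treats Anosov flows and products. Blair \cite{Bl} points out that dynamical conditions like those of \cite{Bl,CG} remain to be found at the critical exponent.

Here we give necessary and sufficient conditions for maximal growth in the whole range $2<p\leq p_c$, on any smooth closed manifold. We also answer the question of \cite{Bl}.

A related picture appears in the work of Alexandrova, Bony and Ramond \cite{ABR} on Schr\"odinger operators at the maximum of the potential. They write the resolvent, and thus the spectral function, as a composition of finite time Fourier integral operators with one operator describing the passage near the trapped point. This passage spreads an incoming wave over the outgoing Lagrangian manifold, and it lowers the order by an amount which depends only on the linearized flow. We study closed geodesics, seen as fixed points of return maps. The finite time part of the spectral function is cut into Lagrangian states, which we call beams, and we estimate what is left of a beam after a long passage. Our fixed points need not be hyperbolic, so the transition operator used in \cite{ABR} is not available. We obtain a bound on what is left, which is all we need, from an uncertainty principle. A second step shows that a large $L^p$ norm is always detected by a single beam.

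\section{Assumptions and main results}

Let $\varphi_t$ be the geodesic flow on $S^*M$ and $\pi:S^*M\to M$ the projection. The linearized flow acts on the Jacobi fields $J$ normal to the geodesic issued from $\rho$ by
\[
\begin{pmatrix}J(t)\\J'(t)\end{pmatrix}=\sM(t,\rho)\begin{pmatrix}J(0)\\J'(0)\end{pmatrix},\qquad
\sM=\begin{pmatrix}\sA&\sB\\ \sC&\sD\end{pmatrix}.
\]
A closed geodesic is a pair $(L,\rho)$ with $L>0$ and $\varphi_L(\rho)=\rho$. The period $L$ need not be primitive. The symplectic map $\sM(L,\rho)$ is then the linearized Poincar\'e map.

\begin{Def}\sl
A closed geodesic $(L,\rho)$ is stable if the powers $\sM(L,\rho)^k$, $k\in\Z$, are bounded. It is focally stable if $\sB(L,\rho)=0$ and the powers $\sD(L,\rho)^k$, $k\in\Z$, are bounded.
\end{Def}

In the second case, all the Jacobi fields vanishing at time $0$ vanish again at time $L$ and remain bounded, while the others may grow linearly. The central result of the paper is the next one.

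\begin{Th}\label{main}\sl
Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\geq2$.
\begin{enumerate}[i)]
\item For $2<p<p_c$, $M$ has maximal $L^p$ growth if and only if it has a stable closed geodesic.
\item $M$ has maximal $L^{p_c}$ growth if and only if it has a stable closed geodesic, or a focally stable closed geodesic, or maximal $L^\infty$ growth.
\end{enumerate}
\end{Th}

Together with \cite{SZ16}, this describes maximal growth in terms of the flow for every $p>2$ when the metric is analytic. The clusters which we construct for the converse statements are not eigenfunctions in general. For eigenfunctions, we note that the Poincar\'e maps of both kinds have their spectrum on the unit circle, and we obtain from Theorem \ref{main} and \cite{SZ02} the

\begin{Co}\sl
Suppose that the Poincar\'e map of each closed geodesic has an eigenvalue off the unit circle. Then the normalized eigenfunctions are $o(\lambda^{\sigma(p)})$ in $L^p$ for $2<p<p_c$. If moreover the loop directions have measure zero at every point, this holds for all $p>2$.
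\end{Co}

\begin{remark}\sl
On a surface, the first two alternatives in ii) together say that some non-hyperbolic closed geodesic has conjugate points. Indeed, if all Jacobi fields are bounded, they oscillate. In the parabolic case one Jacobi field is periodic up to sign, and by Sturm's theorem it has a zero exactly when there are conjugate points.
\end{remark}

We turn to logarithmic improvements. For $0<\tau\leq1$, we use the submultiplicative norm
\[
\|\sM\|_\tau=|\sA|+\tau^{-1}|\sB|+\tau|\sC|+|\sD|,
\]
where $|\cdot|$ is the operator norm. We suppose that, for some $\Lambda,\kappa,t_0>0$, the following holds for all $\rho\in S^*M$ and $t\geq t_0$.
\begin{itemize}
\item[{\it (A1)}] $\dist(\pi\varphi_t(\rho),\pi\rho)+|\sB(t,\rho)|\geq e^{-\Lambda t}$.
\item[{\it (A2)}] If $\dist(\varphi_t(\rho),\rho)\leq e^{-\Lambda t}$, then $\|\sM(t,\rho)\|_\tau\geq t^\kappa$ for all $0<\tau\leq1$.
\end{itemize}
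Assumption {\it (A1)} is of the type used in \cite{CG}. It says that no point is almost conjugate to itself with the maximal multiplicity $n-1$. Assumption {\it (A2)} only concerns almost closed geodesics.

\begin{Th}\label{log}\sl
Under {\it (A1)} and {\it (A2)}, for every $2<p\leq\infty$ there is $\kappa_p>0$ such that
\[
\|\Pi_{\lambda,1/\log\lambda}\|_{L^2\to L^p}\leq C\lambda^{\sigma(p)}(\log\lambda)^{-\kappa_p},\qquad\lambda\geq3 .
\]
\end{Th}

\begin{Co}\label{cases}\sl
The conclusion of Theorem \ref{log} holds in each of the following cases.
\begin{enumerate}[i)]
\item For some $c,\kappa>0$, we have $|\sB(t,\rho)|\geq c$ and $|\sM(t,\rho)|\geq t^\kappa$ for all $\rho$ and $t\geq t_0$.
\item The geodesic flow is partially hyperbolic and {\it (A1)} holds.
\end{enumerate}
\end{Co}

In i) a single large Jacobi field is enough, whereas the absence of conjugate points means that $\sB$ is invertible for all $t\neq0$. For instance, $|\sB|\geq t$ as soon as every geodesic has a nonzero parallel normal Jacobi field. We do not claim that $\kappa_p$ is sharp.

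In Section \ref{Sbeams} we cut the spectral function into beams and show that they control the level sets of a cluster. Section \ref{Sreturn} estimates the return of a beam. The theorems are deduced in Section \ref{Sproofs}, and Appendix \ref{App} states the known results on which we rely.

\section{The spectral function as a sum of beams}\label{Sbeams}

From now on $h=1/\lambda$ is small, $d=n-1$, $U(t)=e^{-itP}$, and $\|\cdot\|$ is the $L^2$ norm. We extend $\varphi_t$ to $T^*M\setminus0$ as the Hamiltonian flow of $E=|\xi|_g$.

\subsection{Representation of the spectral function}

Given $\rho_0\in S^*M$, take normal coordinates $z=(x,s)\in\R^d\times\R$ in which $\rho_0=(0,ds)$. Let $\Phi(z,\eta,E)$ be the solution, near $(0,0,1)$, of
\[
|\partial_z\Phi|_g=E,\qquad\partial_s\Phi>0,\qquad\Phi(x,0,\eta,E)=x\cdot\eta .
\]
The function $\phi(z,\eta)=\Phi(z,\eta,1)$ satisfies
\begin{equation}\label{phi}
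\phi(x,0,\eta)=x\cdot\eta,\qquad\partial_s\phi(0,\eta)=\sqrt{1-|\eta|^2}.
\end{equation}
We fix a small $r>0$, depending only on $(M,g)$. The constants in $\CO(r)$ are independent of $r$, while the other constants may depend on it.

Let $(A_i)$ be a finite pseudodifferential partition of unity near $S^*M$, each $A_i$ being microsupported close to one point $\rho_0$. Let
\[
\chi(P-\lambda)=\int\widetilde\chi(t)e^{it/h}U(t)\,dt,
\]
where $\widetilde\chi\geq0$ is smooth, has integral $1$, and is supported close to $0$. Then $|\chi|\geq1/2$ on $[0,1]$. For small $t$, $A_iU(t)$ is a semiclassical Fourier integral operator of order $0$ associated with the graph of $\varphi_t$. This graph is parametrized by the phase $\Phi(z,\eta,E)-\Phi(z',\eta,E)-tE$, with phase variables $(\eta,E)$. Stationary phase in $(t,E)$ shows that the kernel of $A_i\chi(P-\lambda)$ is, modulo $\CO(h^\infty)$,
\begin{equation}\label{kernel}
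h^{-d}\int e^{i(\phi(z,\eta)-\phi(z',\eta))/h}c(z,z',\eta;h)\,d\eta .
\end{equation}
The amplitude $c$ is bounded in $C^\infty$, and it is supported in $|z|,|z'|,|\eta|\leq r$ if the supports above are small enough.

Fix $0\leq\psi\in C_0^\infty(]-1,1[^d)$ with $\sum_{\nu\in\Z^d}\psi(\cdot-\nu)=1$. For $\sqrt h\leq\alpha\leq1$, put $\psi_\nu(\eta)=\psi(\eta/\alpha-\nu)$.

\begin{Def}\sl
A beam of aperture $\alpha$ and focus $z$ is a function
\[
b(z')=(h\alpha)^{-d/2}\int e^{i(\phi(z',\eta)-\phi(z,\eta))/h}\,\overline{c(z,z',\eta;h)}\,\psi_\nu(\eta)\,d\eta ,
\]
where $\nu\in\Z^d$, $|z|\leq r$, and $\phi,c$ come from one of the kernels \eqref{kernel}.
\end{Def}

In the rest of this section $u=\Pi_{\lambda,\delta}u$, with $\|u\|=1$ and $\delta\leq1$. We write $u=\chi(P-\lambda)f$, where $f=\Pi_{\lambda,\delta}f$ and $\|f\|\leq2$, and we set
\[
\beta_\alpha=\sup\{|\<f,b\>|;\ b\text{ is a beam of aperture }\alpha\}.
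\]
Take a Schwartz function $\chi_1\geq{\bf 1}_{[0,1]}$ with Fourier transform supported in $[-1,1]$. For $1\leq T\leq1/\delta$ and any beam $b$, we have
\begin{equation}\label{average}
|\<f,b\>|^2\leq4\big\<\chi_1(T(P-\lambda))b,b\big\>\leq\frac CT\int_0^T|\<U(t)b,b\>|\,dt .
\end{equation}

\subsection{Level sets of a cluster}

For $\alpha>0$ we define
\[
H(\alpha)=(\alpha/h)^{d/2},\qquad\CV(\alpha)=h^n\alpha^{-d-2},\qquad\CL(\alpha)=\frac{|\{|u|>H(\alpha)\}|}{\CV(\alpha)} .
\]
The first two quantities are the height and the volume of the focal region of a beam, and $H^{p_c}\CV=h^{-1}$. Chebyshev's inequality in $L^2$ and in $L^{p_c}$, and \eqref{lorentz}, give
\begin{equation}\label{weak}
\CL(\alpha)\leq C\min(1,\alpha^2/h),\qquad h\|u\|_{L^{p_c}}^{p_c}\leq C\sup_{\alpha>0}\CL(\alpha)^{\frac2{n+1}} .
\end{equation}

\begin{Prop}\label{inverse}\sl
Let $\sqrt h\leq\alpha\leq1$, $h\leq\alpha_0\leq\alpha$ and $K=\alpha/\alpha_0$. Then
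\[
\CL(\alpha_0)\leq C\big(K^{-1/n}+K^d(\beta_\alpha+h)^2\big)^{\frac2{n+1}} .
\]
If $\alpha=1$, this holds for all $\alpha_0\geq h$ and without the term $K^{-1/n}$.
\end{Prop}

This is an analogue of the refined Strichartz inequalities (see B\'egout and Vargas \cite{BV}). The proof uses the Whitney decomposition of \cite{TVV} and Lee's bilinear estimate, as in \cite{BS15,BS19}. It is essential for us that no power of $h$ is lost. This comes from a preliminary localization, related to the $\varepsilon$-removal argument of \cite{TV}. We work with the operator
\begin{equation}\label{T}
\CT F(z)=h^{-d/2}\chi_0(|z|)\int e^{i\phi(z,\eta)/h}\chi_0(|\eta|)F(\eta)\,d\eta,
\end{equation}
where $\chi_0\in C_0^\infty(]-2r,2r[;[0,1])$ equals $1$ on $[-r,r]$.

\begin{Lem}\label{bilinear}\sl
Let $q=\frac{n+2}n$, let $I$ be an interval of length $\ell\leq r$, and let $\alpha\leq3r$ satisfy $\mu:=\alpha^2\ell/h\geq r$. Suppose that the supports of $F_1,F_2$ lie in $\{|\eta|\leq r\}$ and in a common cube of side $5\alpha$, at distance at least $3\alpha/4$ from each other. Then, for every $\varepsilon>0$,
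\[
\|\CT F_1\,\CT F_2\|_{L^q(\{s\in I\})}\leq C_\varepsilon\,\mu^\varepsilon H(\alpha)^2\CV(\alpha)^{1/q}\|F_1\|\|F_2\| .
\]
\end{Lem}

\begin{proof}
Let $I=[s_0,s_0+\ell]$, and pick $\eta_0$ in the support of $F_1$. In the coordinates $(y,s)$, where $y=\partial_\eta\phi(z,\eta_0)$, Taylor's formula and \eqref{phi} give
\[
\phi(z,\eta_0+v)=\phi(z,\eta_0)+y\cdot v+N(y,s,v)v\cdot v,\qquad\partial_sN=-\tfrac12{\rm Id}+\CO(r),
\]
with a smooth matrix $N$. We cut the slab $\{s\in I\}$ into the cells
\[
y=\alpha\ell(m+X),\quad s=s_0+\ell S,\qquad (X,S)\in[0,1]^n,\quad m\in\Z^d,
\]
and keep those which meet $\{|z|\leq2r\}$. With $v=\alpha V$, we have
\[
\big(\phi(z,\eta_0+v)-\phi(z,\eta_0)\big)/h=\mu\Theta_m(V)+\mu\phi_m(X,S,V),
\]
where
\begin{align*}
\Theta_m&=m\cdot V+\ell^{-1}N(\alpha\ell m,s_0,\alpha V)V\cdot V,\\
\phi_m&=X\cdot V+\ell^{-1}\big(N(y,s,\alpha V)-N(\alpha\ell m,s_0,\alpha V)\big)V\cdot V .
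\end{align*}
The $\phi_m$ are bounded in $C^\infty$, and $\phi_m=X\cdot V-S|V|^2/2+\CO(r)$ in $C^3$. Hence Theorem \ref{lee} applies to $\CT_mG=\int e^{i\mu\phi_m}G\,dV$. Put
\[
G_i(V)=\alpha^{d/2}F_i(\eta_0+\alpha V),\qquad G_{i,m}=e^{i\mu\Theta_m}G_i,\qquad W_{i,m}=\|\<D_V/\mu\>^{-d}G_{i,m}\| .
\]
Choose cutoffs $0\leq\omega_i\leq1$, bounded in $C_0^\infty([-6,6]^d)$ and equal to $1$ on the support of $G_i$, whose supports are at distance at least $1/2$. On the cell $m$ we have $|\CT F_i|\leq H(\alpha)|\CT_m(\omega_iG_{i,m})|$.

Split $G_{i,m}$ at the frequency $C\mu$, with $C$ large. The low frequency part has norm $\CO(W_{i,m})$. By integration by parts in $V$, the high frequency part contributes $\CO(\mu^{-\infty})W_{i,m}$ to $\CT_m(\omega_iG_{i,m})$, uniformly on the cell. Therefore
\[
\|\CT_m(\omega_1G_{1,m})\,\CT_m(\omega_2G_{2,m})\|_{L^q([0,1]^n)}\leq C_\varepsilon\mu^{\varepsilon-n/q}W_{1,m}W_{2,m}.
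\]
A cell has volume comparable to $(\alpha\ell)^d\ell=\mu^n\CV(\alpha)$. The lemma thus follows by summation over $m$, once we know that
\begin{equation}\label{bessel}
\sum_mW_{i,m}^2\leq C\|G_i\|^2=C\|F_i\|^2 .
\end{equation}
For $R\geq1$, let $B_m={\bf 1}_{|D_V|\leq R\mu}\,e^{i\mu\Theta_m}\omega_i$, which has norm at most $1$. In each $C^k$ norm,
\[
\Theta_m-\Theta_{m'}=(m-m')\cdot V+\CO(\alpha|m-m'|).
\]
So, for $|m-m'|\geq CR$, the Fourier transform of $\omega_i^2e^{i\mu(\Theta_m-\Theta_{m'})}$ is $\CO((\mu|m-m'|)^{-\infty})$ on the ball of radius $2R\mu$, and $\|B_mB_{m'}^*\|\leq C|m-m'|^{-d-1}$. Schur's test gives $\sum_m\|B_mG_i\|^2\leq CR^d\|G_i\|^2$. Multiplying by $R^{-2d}$ and summing over dyadic $R$, we get \eqref{bessel}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
Write $H_0=H(\alpha_0)\geq1$ and $\CV_0=\CV(\alpha_0)$. Modulo $\CO(h^\infty)$, $u$ is a finite sum of functions $v$ obtained by applying a kernel \eqref{kernel} to $f$. It is therefore enough to estimate the measure of $\CE=\{|v|>c_0H_0\}$, for a fixed $c_0>0$. Expanding $c$ in a Fourier series in $z$, and using the adjoint of the first bound in \eqref{stein}, we obtain
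\begin{equation}\label{series}
v=\sum_{k\in\Z^n}e^{ik\cdot z}\,\CT F_k,\qquad\|F_k\|=\CO(\<k\>^{-\infty}),
\end{equation}
with $F_k$ supported in $|\eta|\leq r$. Then $v=\sum_\nu v_\nu$, where $v_\nu=\sum_ke^{ik\cdot z}\CT(\psi_\nu F_k)$. By construction $v_\nu(z)=H(\alpha)\<f,b\>$ for a beam $b$ of focus $z$. Thus
\begin{equation}\label{pieces}
\|v_\nu\|_{L^\infty}\leq H(\alpha)\beta_\alpha,\qquad\sum_\nu\|v_\nu(\cdot,s)\|_{L^2_x}^2\leq C .
\end{equation}

We first localize in $s$. Cut $\R$ into intervals $I$ of length $\ell=\min(C_0h/\alpha_0^2,r)$, and let $\CE_I=\CE\cap\{s\in I\}$. From \eqref{series},
\[
H_0|\CE|\leq C\sup\{\|\CT^*G\|;\ |G|\leq{\bf 1}_\CE\}.
\]
Split $G$ according to the intervals and expand $\|\CT^*G\|^2$. For equal or adjacent intervals we use the second bound in \eqref{stein}, and for the other pairs we use \eqref{disp}. If $\ell=r$, there are boundedly many intervals and we use \eqref{stein} for all pairs. This gives
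\[
H_0^2|\CE|^2\leq Ch^{-2/p_c}\sum_I|\CE_I|^{2-2/p_c}+CC_0^{-d/2}H_0^2|\CE|^2 .
\]
We fix $C_0\geq1$ so large that the last term is absorbed. Since $1-2/p_c=2/(n+1)$, we find
\begin{equation}\label{slab}
|\CE|/\CV_0\leq C\sup_I\big(|\CE_I|/\CV_0\big)^{\frac2{n+1}} .
\end{equation}

Next we decompose $v^2$. For a dyadic cube $Q\subset\Z^d$, let $v_Q=\sum_{\nu\in Q}v_\nu$. Two cubes of the same size are called neighbors if they are equal or adjacent. We write $Q\sim Q'$ if they are not neighbors but their parents are. Then
\[
v^2=w+w',\qquad w'=\sum_{j\geq2}\ \sum_{Q\sim Q'\text{ of side }2^j}v_Qv_{Q'},
\]
where $w$ is the sum of the $v_\nu v_{\nu'}$ for which the cubes of side $4$ containing $\nu$ and $\nu'$ are neighbors. If $\alpha=1$, then $w'=0$.

To the nonzero terms of $w'$ we apply Lemma \ref{bilinear}, with the aperture $\alpha_j=2^j\alpha$. Here $r\leq\mu\leq C_0(\alpha_j/\alpha_0)^2$, and
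\[
H(\alpha_j)^2\CV(\alpha_j)^{1/q}=H_0^2\CV_0^{1/q}(\alpha_j/\alpha_0)^{-\frac2{n+2}} .
\]
Take $\varepsilon=\frac1{2(n+2)}$. We sum over $Q\sim Q'$ by the Cauchy--Schwarz inequality, and then over the Fourier indices and over $j$. We get $\|w'\|_{L^q(\{s\in I\})}\leq CH_0^2\CV_0^{1/q}K^{-\frac1{n+2}}$, so that
\begin{equation}\label{far}
\big|\{s\in I,\ |w'|>c_0^2H_0^2/2\}\big|\leq C\CV_0K^{-1/n}.
\end{equation}

Two terms $v_\nu v_{\nu'}$ and $v_{\tilde\nu}v_{\tilde\nu'}$ of $w$ with $|\nu-\tilde\nu|\geq C$ are orthogonal in $L^2_x$ modulo $\CO(h^\infty)$. Indeed, their scalar product has the phase $\phi(z,\eta_1)+\phi(z,\eta_2)-\phi(z,\eta_3)-\phi(z,\eta_4)$. Its gradient in $x$ has size $\alpha|\nu-\tilde\nu|\geq\sqrt h$, and its higher derivatives in $x$ are $\CO(\alpha|\nu-\tilde\nu|)$. By \eqref{pieces},
\[
\|w(\cdot,s)\|_{L^2_x}^2\leq CH(\alpha)^2(\beta_\alpha+h)^2=CK^dH_0^2(\beta_\alpha+h)^2 .
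\]
As $\ell H_0^{-2}\leq C_0\CV_0$, this implies
\begin{equation}\label{near}
\big|\{s\in I,\ |w|>c_0^2H_0^2/2\}\big|\leq C\CV_0K^d(\beta_\alpha+h)^2 .
\end{equation}
The sets in \eqref{far} and \eqref{near} cover $\CE_I$, and \eqref{slab} concludes the proof.
\end{proof}

\section{The return of a beam}\label{Sreturn}

\subsection{Localization and uncertainty}

Let $b$ be a beam of focus $z$, aperture $\alpha$ and index $\nu$. All the constants below are uniform in $b$. The function $\Phi(z',\eta,E)-\Phi(z,\eta,E)$ generates symplectic coordinates $(y,\theta,\eta,E)$ near $\rho_0$, where $(y,\theta)$ is its gradient in $(\eta,E)$. In these coordinates the flow is the translation in $\theta$, and the fiber $T_z^*M$ is $\{y=0,\ \theta=0\}$. Let
\[
\Omega_k=\{|y|,|\theta|,|\eta|,|E-1|<kr'\}.
\]
We choose $r'=\CO(r)$ so that $\Omega_1$ contains the points $(z',\partial_{z'}\phi(z',\eta))$ with $|z'|\leq r$ and $|\eta|\leq(1+\sqrt d)r$. For $r$ small, $20r'<1/2$ and the coordinates are defined near $\overline{\Omega_{20}}$. Let $\zeta_1\in C_0^\infty(\Omega_2)$ equal $1$ on $\Omega_1$, and let $\zeta\in C_0^\infty(\Omega_{20})$ equal $1$ on $\Omega_{10}$. We introduce symbols and widths, for $1\leq j\leq d$:
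\begin{align*}
a_0&=\zeta\,(E-1),&a_j&=\zeta\,y_j,&a_{d+j}&=\zeta\,(\eta_j-\alpha\nu_j),\\
w_0&=h,&w_j&=h/\alpha,&w_{d+j}&=\alpha .
\end{align*}
Note that $w_j\leq\alpha$ for all $j$. If $\alpha\leq r$ and $b\neq0$, the center of $b$ is the point $\rho=(0,0,\alpha\nu,1)\in S_z^*M$, and its axis is $\gamma=\{\varphi_\theta(\rho);\ |\theta|\leq2r'\}$.

\begin{Lem}\label{loc}\sl
We have $\|b\|\leq C$, $\|b-\Op(\zeta_1)b\|\leq Ch$ and $\|\Op(a_j)b\|\leq Cw_j$ for $0\leq j\leq2d$. If $\alpha\leq r$ and the symbol $a$ equals a constant $a_*$ on $\gamma$, then
\begin{equation}\label{freeze}
\|\Op(a)b-a_*b\|\leq C\alpha\|a\|_{C^N}.
\end{equation}
\end{Lem}

\begin{proof}
The bound on $\|b\|$ is the first inequality in \eqref{stein}. Modulo $\CO(h)$ in $L^2$, the operators $\Op(\zeta_1)$ and $\Op(a_j)$ multiply the amplitude of $b$ by their symbol evaluated at $(z',\partial_{z'}\phi(z',\eta))$. This factor is $1$ for $\zeta_1$, $0$ for $a_0$, and $\eta_j-\alpha\nu_j=\CO(\alpha)$ for $a_{d+j}$. For $a_j$ with $1\leq j\leq d$, it is the derivative of the phase in $\eta_j$, and an integration by parts gives $\CO(h/\alpha)$. Finally, Taylor's formula gives $\zeta_1(a-a_*)=\sum_je_ja_j$ with symbols $e_j$ controlled by the derivatives of $a$, and \eqref{freeze} follows from the calculus.
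\end{proof}

The next lemma is a positive commutator estimate in the manner of Putnam and Kato \cite{Ka}. Commutators of defining functions play a similar role in Dyatlov's work on trapping \cite{Dy}.

\begin{Lem}\label{unc}\sl
Let $Y,Y'$ be bounded self-adjoint operators, $G=\frac ih[Y',Y]$ and $w>0$. Then, for all vectors $v,v'$,
\[
\big|\big\<\<Y/w\>^{-2}Gv,v'\big\>\big|\leq\frac{\pi w}{2h}\big(\|Y'v\|\|v'\|+\|v\|\|Y'v'\|\big)+\frac{\|[Y,G]\|}{w}\|v\|\|v'\| .
\]
\end{Lem}

\begin{proof}
Duhamel's formula gives
\[
[Y',e^{i\xi Y/w}]=\frac{\xi h}w\int_0^1e^{i(1-\vartheta)\xi Y/w}Ge^{i\vartheta\xi Y/w}\,d\vartheta=\frac{\xi h}w\big(e^{i\xi Y/w}G+R_\xi\big),
\]
with $\|R_\xi\|\leq|\xi|\,\|[Y,G]\|/w$. Since $\arctan x=\frac12\int e^{-|\xi|}\frac{e^{i\xi x}-1}{i\xi}\,d\xi$, we obtain
\[
\frac{iw}h\big[Y',\arctan(Y/w)\big]=\<Y/w\>^{-2}G+R,\qquad\|R\|\leq\|[Y,G]\|/w .
\]
It remains to expand the commutator and to use $|\arctan|\leq\pi/2$.
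\end{proof}

We shall need to compare two descriptions of the linearized flow. At $\rho'\in S^*M\cap\Omega_{10}$, both $(dy,d\eta)$ and $(J,J')$ are coordinates on the quotient of $T_{\rho'}S^*M$ by the direction of the flow. Let $\sL(\rho')$ be the map from the first to the second. It is smooth and invertible. Its upper right block vanishes when $y=0$ and $\theta=0$, since the $\partial_{\eta_k}$ are then tangent to $S^*_zM$. If $\widetilde\sM$ denotes the matrix of $d\varphi_t(\rho')$ in the coordinates $(dy,d\eta)$, then
\begin{equation}\label{change}
\sM(t,\rho')=\sL(\varphi_t(\rho'))\,\widetilde\sM\,\sL(\rho')^{-1}.
\end{equation}

\subsection{Narrow beams}

We write $a^t=a\circ\varphi_t$ and $b'=U(-t)b$, so that $\<U(t)b,b\>=\<b,b'\>$. By Lemma \ref{loc} and \eqref{egorov}, for $t\geq0$,
\begin{equation}\label{locprime}
\|\Op(a_j^t)b'\|\leq Cw_j+Che^{Ct}.
\end{equation}

\begin{Prop}\label{narrow}\sl
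There are $\alpha_1,\varepsilon_1,c_1>0$ with the following property. Let $b$ be a beam of aperture $\alpha\leq\alpha_1$ and center $\rho$, and let $0\leq t\leq c_1|\log\alpha|$. If $|\<U(t)b,b\>|>\alpha^{\varepsilon_1}$, there is $t'$ such that $|t'-t|\leq1$, $\dist(\varphi_{t'}(\rho),\rho)\leq\alpha^{\varepsilon_1}$ and
\begin{equation}\label{overlap}
|\<U(t)b,b\>|\leq C\|\sM(t',\rho)\|_\tau^{-1/2},\qquad\tau=\max(h/\alpha^2,\alpha^{\varepsilon_1}).
\end{equation}
\end{Prop}

\begin{remark}\sl
Suppose that $n=2$ and $\sM={\rm diag}(e^{\mu t},e^{-\mu t})$. As $t\to+\infty$, the graph of $\sM$ tends to the product of the unstable line with the stable line, which is the linearization of the relation $\Lambda_+\times\Lambda_-$ of \cite{ABR}. The right hand side of \eqref{overlap} is then of size $e^{-\mu t/2}$. This is the factor which, at logarithmic times, lowers the order in that work.
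\end{remark}

\begin{proof}
Let $\varepsilon_1=1/(4N)$. We take $c_1$ and $\alpha_1$ so small that each of the finitely many factors $Ce^{Ct}$ below is at most $\alpha^{-\varepsilon_1}$.

Suppose that $\dist(\varphi_t(\gamma),\gamma)\geq\alpha^{2\varepsilon_1}$. Then there is a real symbol $a$ with $a=1$ on $\gamma$, $a^t=0$ on $\gamma$ and $\|a\|_{C^N}\leq C\alpha^{-1/2}$. From \eqref{freeze} and \eqref{egorov},
\[
|\<U(t)b,b\>|\leq|\<U(t)\Op(a^t)b,b\>|+Ce^{Ct}\alpha^{1/2}\leq Ce^{Ct}\alpha^{1/2}\leq\alpha^{\varepsilon_1},
\]
which is excluded. Hence there is $t'$ with $|t'-t|\leq4r'$ and $\dist(\varphi_{t'}(\rho),\rho)\leq C\alpha^{2\varepsilon_1}\leq\alpha^{\varepsilon_1}$. In particular $\varphi_t(\gamma)\subset\Omega_{10}$.

Let $1\leq j,k\leq2d$. Near $\gamma$, the functions $a_k$ and $a_j^t$ are invariant under the flow. Their Poisson bracket $g_{jk}=\{a_k,a_j^t\}$ is therefore constant on $\gamma$. Up to sign and order, the numbers $g_{jk}(\rho)$ are the entries of the matrix $\widetilde\sM$ of $d\varphi_{t'}(\rho)$. We apply Lemma \ref{unc} with
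\[
Y=\Op(a_j^t),\qquad Y'=\Op(a_k),\qquad w=w_j,\qquad v=v'=b .
\]
Here $G=\Op(g_{jk})+\CO(he^{Ct})$, $\|[Y,G]\|\leq Che^{Ct}$ and $h/w_j\leq\alpha$. Moreover $Gb=g_{jk}(\rho)b+\CO(\alpha e^{Ct})$ by \eqref{freeze}. Thus
\[
|g_{jk}(\rho)|\,\|\<Y/w_j\>^{-1}b\|^2\leq Cw_jw_k/h+C\alpha e^{Ct}.
\]
On the other hand $\|\<Y/w_j\>b'\|\leq C$ by \eqref{locprime}. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{entries}
|g_{jk}(\rho)|\,|\<b,b'\>|^2\leq C\big(w_jw_k/h+\alpha^{\varepsilon_1}\big).
\end{equation}
The ratio $w_jw_k/h$ equals $1$ for the entries of $\widetilde\sA$ and $\widetilde\sD$, $h/\alpha^2$ for those of $\widetilde\sB$, and $\alpha^2/h$ for those of $\widetilde\sC$. It follows that $\|\widetilde\sM\|_\tau|\<b,b'\>|^2\leq C$. Indeed, the only term not covered by \eqref{entries} is $\tau|\widetilde\sC|$ when $\tau=\alpha^{\varepsilon_1}$, and it is then at most $Ce^{Ct}\alpha^{\varepsilon_1}\leq1$.

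Finally, the upper right block of $\sL(\rho)^{-1}$ is zero, and that of $\sL(\varphi_{t'}(\rho))$ is $\CO(\alpha^{\varepsilon_1})=\CO(\tau)$. Both maps are bounded for $\|\cdot\|_\tau$, and \eqref{change} gives \eqref{overlap}.
\end{proof}

\subsection{Wide beams}

The flow cannot be linearized across a wide beam, but only the block $\sB$ is needed in that case.

\begin{Prop}\label{wide}\sl
Suppose {\it (A1)}. For any beam of aperture $\alpha\geq h^{1/4}$ and any $t\geq t_0+1$,
\[
|\<U(t)b,b\>|\leq Ce^{Ct}h^{1/8}.
\]
\end{Prop}

\begin{proof}
Let $g_{jk}=\{a_k,a_j^t\}$ for $1\leq j,k\leq d$, and
\[
\Sigma=a_0^2+\sum_{j=1}^d\big(a_j^2+(a_j^t)^2\big)+\sum_{j,k=1}^dg_{jk}^2 .
\]
We claim that $\Sigma\geq e^{-2C't}$ on the support of $\zeta_1\zeta_1^t$, if $C'$ is large enough. Suppose that this fails at some point. Set $y=0$ and $E=1$ at this point, which moves it by $\CO(e^{-C't})$, and then follow the flow until $\theta=0$. We reach a point $\rho'\in S_z^*M$. For some $t'$ with $|t'-t|\leq1$, we have $\theta=0$ and $y=\CO(e^{(C-C')t})$ at $\varphi_{t'}(\rho')$, and the block $\widetilde\sB$ of $d\varphi_{t'}(\rho')$ is also $\CO(e^{(C-C')t})$. Here $C$ is independent of $C'$. Using \eqref{change}, we get
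\[
\dist(\pi\varphi_{t'}(\rho'),\pi\rho')+|\sB(t',\rho')|\leq Ce^{(2C-C')t}.
\]
This contradicts {\it (A1)} for $C'$ large, and the claim is proved.

Dividing by $\Sigma$, we can write
\[
\zeta_1\zeta_1^t=\sum_{j=0}^de_ja_j+\sum_{j=1}^de_j'a_j^t+\sum_{j,k=1}^de_{jk}g_{jk},
\]
with real symbols whose $C^N$ norms are $\CO(e^{Ct})$. By Lemma \ref{loc} and \eqref{egorov}, we have $\<b,b'\>=\<\Op(\zeta_1\zeta_1^t)b,b'\>+\CO(he^{Ct})$. The first two sums contribute $\CO(e^{Ct}h/\alpha)$, by Lemma \ref{loc} and \eqref{locprime}.

For a term of the third sum, let $Y=\Op(a_j^t)$, $Y'=\Op(a_k)$, $G=\frac ih[Y',Y]$ and $w=\sqrt h$. Modulo $\CO(he^{Ct})$, its contribution is bounded by
\[
\|\<Y/w\>^{-1}Gb\|\ \|\<Y/w\>\Op(e_{jk})b'\| .
\]
The second factor is $\CO(e^{Ct})$, by \eqref{locprime} and a commutation. Similarly $\|Y'Gb\|\leq Ce^{Ct}h/\alpha$. Lemma \ref{unc}, with $v=b$ and $v'=Gb$, gives
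\[
\|\<Y/w\>^{-1}Gb\|^2\leq Ce^{Ct}\big(\sqrt h/\alpha+\sqrt h\big)\leq Ce^{Ct}h^{1/4},
\]
and the proposition follows.
\end{proof}

\section{Growth of spectral clusters}\label{Sproofs}

\subsection{Proof of Theorem \ref{main}: necessity}

Let $2<p\leq p_c$, and let $u_j$ be normalized clusters of width $\delta_j\to0$ with $h_j\to0$ and $\|u_j\|_{L^p}\geq ch_j^{-\sigma(p)}$. We often omit $j$, and we pass freely to subsequences.

There are numbers $\alpha_0=\alpha_{0,j}$ such that $\CL(\alpha_0)\geq c$, and hence $\alpha_0\geq c\sqrt h$. For $p=p_c$ this follows from \eqref{weak}. For $p<p_c$, the layer cake formula reads
\[
h^{p\sigma(p)}\|u\|_{L^p}^p=\frac{pd}2\int_0^\infty x^{d(p-p_c)/2}\CL(x\sqrt h)\,\frac{dx}x .
\]
Since $-2<d(p-p_c)/2<0$ and $\CL(x\sqrt h)\leq C\min(1,x^2)$, the contributions of small and large $x$ are uniformly small. So, for $p<p_c$, we can take in addition $\alpha_0\leq C\sqrt h$.

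If $\alpha_0$ does not tend to $0$, then $p=p_c$ and $\|u\|_{L^\infty}\geq H(\alpha_0)\geq ch^{-d/2}$ along a subsequence. In this case $G_\infty>0$.

Suppose now that $\alpha_0\to0$. Proposition \ref{inverse}, with a large fixed $K$, gives beams $b_j$ of aperture $\alpha=K\alpha_0\to0$ such that $|\<f_j,b_j\>|\geq c$. We may assume that their centers $\rho_j$ converge to some $\rho$, and that $\tau_j=\max(h/\alpha^2,\alpha^{\varepsilon_1})$ converges to some $\tau_\infty\in[0,1]$. If $p<p_c$, then $\tau_\infty>0$. By \eqref{average} and Fatou's lemma, for every $T\geq1$,
\[
\frac1T\int_0^T\limsup_j|\<U(t)b_j,b_j\>|\,dt\geq c ,
\]
with $c>0$ independent of $T$. The integrand is bounded, so it exceeds $c/2$ for arbitrarily large $t$. For each such $t$, Proposition \ref{narrow} gives, along a subsequence, times $t_j'\to L\in[t-1,t+1]$ such that
\begin{equation}\label{limit}
\varphi_L(\rho)=\rho,\qquad\|\sM(t_j',\rho_j)\|_{\tau_j}\leq C,
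\end{equation}
with $C$ independent of $t$. In particular $\rho$ is periodic. Let $L_0$ be its primitive period.

If $\tau_\infty>0$, then $\sM(L_0,\rho)^k$ is bounded along a sequence $k\to+\infty$. Its eigenvalues thus have modulus at most $1$, and in fact equal to $1$ since the determinant is $1$. There is no nontrivial Jordan block either. So $(L_0,\rho)$ is stable.

If $\tau_\infty=0$, then \eqref{limit} gives $\sB(L,\rho)=0$ and $|\sA(L,\rho)|+|\sD(L,\rho)|\leq C$ for arbitrarily large periods $L$. The periods for which $\sB=0$ form a group $L_1\Z$. On this group $\sD(kL_1,\rho)=\sD(L_1,\rho)^k$ and $\sA={}^t\sD^{-1}$. Hence $\sD(L_1,\rho)^{\pm k}$ are bounded along a sequence $k\to+\infty$, and the Jordan form shows that $(L_1,\rho)$ is focally stable.\qed

\subsection{Proof of Theorem \ref{main}: sufficiency}

Bernstein's inequality \eqref{bernstein} gives $G_\infty\leq CG_{p_c}$, which settles the last alternative in ii). For the others we use Gaussian beams. The stable case is the classical construction \cite{Ra}. In the focally stable case, the beam closes up only approximately.

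Let $(L,\rho)$ be the closed geodesic. In the stable case we take $L=L_0$, the primitive period. In the focally stable case we take for $L$ the least positive period with $\sB=0$. These choices preserve the stability properties. Let $(s,y)\in\R\times\R^d$ be Fermi coordinates along the geodesic, and write Jacobi's equation as $J''+\mathcal K(s)J=0$. For a complex symmetric matrix $Z_0$ with $\im Z_0>0$, the equation
\begin{equation}\label{osc}
2i\partial_s\Psi=\big(-\Delta_Y+\mathcal K(s)Y\cdot Y\big)\Psi
\end{equation}
has an $L^2_Y$-normalized solution
\[
\Psi(s,Y)=c(s)e^{iZ(s)Y\cdot Y/2},\qquad Z=(\sC+\sD Z_0)(\sA+\sB Z_0)^{-1},\qquad|c|=\det(\im Z/\pi)^{1/4}.
\]
Since $g^{ss}=1+\mathcal K(s)y\cdot y+\CO(|y|^3)$, and the other coefficients are Euclidean modulo $\CO(|y|^2)$, the function $v=\lambda^{d/4}e^{i\lambda s}\Psi(s,\sqrt\lambda y)$, cut off to small $|y|$, satisfies
\[
(\Delta_g+\lambda^2)v=\CO_{Z_0}(\lambda^{1/2})
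\]
in $L^2$ on bounded intervals of $s$. We regard $\Psi(s,\cdot)$ as a function on the normal space to the geodesic, so that \eqref{osc} is $L$-periodic.

In the stable case, $\sM(L,\rho)$ lies in a compact subgroup of the symplectic group, and such a subgroup fixes a point $Z_0$ of the Siegel half-space. With this choice $\Psi(L)=e^{i\vartheta}\Psi(0)$ for some $\vartheta\in\R$.

In the focally stable case, there is a real matrix $\sS>0$ with $\sD\,\sS\,{}^t\sD=\sS$ at time $L$. We take $Z_0=iR\sS$, with $R$ large. Then $Z(L)=Z_0+\sC\,{}^t\sD$. As $\Psi(0)$ has width $R^{-1/2}$, this gives $\|\Psi(L)-e^{i\vartheta}\Psi(0)\|\leq C/R$ for some $\vartheta\in\R$.

In both cases, let $\lambda\to\infty$ along the sequence $e^{-i\lambda L}=e^{i\vartheta}$. The evolution \eqref{osc} is unitary, so $\|\Psi(s)-e^{-i\lambda L}\Psi(s-L)\|$ does not depend on $s$. Let $\chi_2\in C_0^\infty(]-L,L[)$ satisfy $\chi_2(s)+\chi_2(s-L)=1$ on $[0,L]$. We define $u$ on $M$ by summing $\chi_2v$ over the preimages of each point in Fermi coordinates. The leading terms containing $\chi_2'$ combine into $2i\lambda\chi_2'(s)(v(s)-v(s-L))$, for $s\in[0,L]$. Hence, for $\lambda$ large,
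\begin{equation}\label{quasi}
\|u\|\leq C,\qquad\|(\Delta_g+\lambda^2)u\|\leq\varepsilon\lambda .
\end{equation}
Here $\varepsilon=C\lambda^{-1/2}$ in the stable case. In the other case $\varepsilon=C/R+C_R\lambda^{-1/2}$, and $C$ is independent of $R$.

We now bound $u$ from below. In the stable case, $|u|\geq c\lambda^{d/4}$ on the $\lambda^{-1/2}$-neighborhood of an arc free of self-intersection points. So $\|u\|_{L^p}\geq c\lambda^{\sigma(p)}$ for $2<p\leq p_c$. In the focally stable case, the symplectic relations give
\[
(\im Z(s))^{-1}=R^{-1}\sA\,\sS^{-1}\,{}^t\sA+R\,\sB\,\sS\,{}^t\sB .
\]
This matrix is at least $c/R$ on $[-L,L]$, and it is comparable to $1/R$ for $|s|\leq1/R$. Thus $|v|\geq c(\lambda R)^{d/4}$ on the set
\[
\big\{1/(2R)\leq s\leq1/R,\ |y|\leq(\lambda R)^{-1/2}\big\}.
\]
We check that the other preimages of this set cause no cancellation. Near $s=kL_0$, with $0<|kL_0|<L$, we have $\sB\neq0$. The matrix above then has an eigenvalue at least $cR$, and $|v|\leq CR^{-1/2}(\lambda R)^{d/4}$. For $R$ large, the remaining branches of the geodesic do not meet the arc $1/(2R)\leq s\leq1/R$, and they contribute $\CO_R(\lambda^{-\infty})$. Therefore
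\[
\|u\|_{L^{p_c}}^{p_c}\geq c\,(\lambda R)^{\frac{d+2}2}(\lambda R)^{-\frac d2}R^{-1}=c\lambda ,
\]
with $c$ independent of $R$, for $R$ large and $\lambda\geq\lambda(R)$.

Finally, let $0<\delta<1$ and $u'=u-\Pi_{\lambda-\delta,2\delta}u$. From \eqref{quasi} we have $\|u'\|\leq\varepsilon/\delta$, and \eqref{qm} gives $\|u'\|_{L^p}\leq C\lambda^{\sigma(p)}\varepsilon/\delta$. For fixed $\delta$, we make $\varepsilon/\delta$ as small as we wish by taking $R$ large and then $\lambda$ large. The lower bounds above thus hold for $\Pi_{\lambda-\delta,2\delta}u$, with constants independent of $\delta$. This proves that $G_p>0$ in the stated ranges.\qed

\subsection{Proof of Theorem \ref{log}}

We may assume that $\kappa\leq1$ and that $\lambda$ is large. Let $u$ be a normalized cluster of width $1/\log\lambda$, and let $T=c_2\log\lambda$ with $c_2>0$ small. For $t_0+1\leq t\leq T$, every beam satisfies
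\[
|\<U(t)b,b\>|\leq Ct^{-\kappa/2}+Ch^c .
\]
For $\alpha\geq h^{1/4}$ this is Proposition \ref{wide}. For $\alpha\leq h^{1/4}$ it follows from Proposition \ref{narrow} and {\it (A2)}, because $T\leq c_1|\log\alpha|$ and $\alpha^{\varepsilon_1}\leq e^{-\Lambda(T+1)}$ when $c_2$ is small. By \eqref{average}, we get $\beta_\alpha^2\leq CT^{-\kappa/2}$ for all apertures.

Let $K=T^{\kappa/(4d)}$. If $K\alpha_0\leq\sqrt h$, then $\CL(\alpha_0)\leq CK^{-2}$ by \eqref{weak}. Otherwise Proposition \ref{inverse}, with $\alpha=\min(K\alpha_0,1)$, gives
\[
\CL(\alpha_0)\leq C\big(K^{-1/n}+T^{-\kappa/4}\big)^{\frac2{n+1}}.
\]
The second inequality in \eqref{weak} now proves the theorem for $p=p_c$. The smaller exponents follow by interpolation with $L^2$, and the larger ones from \eqref{bernstein}.\qed

\begin{proof}[Proof of Corollary \ref{cases}]
In case i), {\it (A1)} is clear. Since
\[
\tau^{-1}|\sB|+\tau|\sC|\geq\max\big(|\sB|,2\sqrt{|\sB||\sC|}\big),
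\]
we have $\|\sM\|_\tau\geq c|\sM|^{1/2}$, and {\it (A2)} holds with the exponent $\kappa/3$ for large $t$.

In case ii), the linearized flow preserves a continuous splitting $E^u\oplus E'$, where $E^u\neq0$ is uniformly expanded and dominates $E'$. Let $t$ be large and $\dist(\varphi_t(\rho),\rho)\leq e^{-\Lambda t}$. We identify the normal spaces at these two points by an isometry close to the identity, acting in the same way on $J$ and $J'$. By domination and uniform continuity, $\sM(t,\rho)$ maps the cone $\{v^u+v';\ |v'|\leq|v^u|\}$ at $\rho$ into itself, and it expands the vectors of this cone by at least $ce^{ct}$. Its spectral radius is therefore at least $ce^{ct}$. A submultiplicative norm dominates the spectral radius, so {\it (A2)} holds.
\end{proof}

\appendix
\section{Elements of semiclassical and harmonic analysis}\label{App}

\subsection{Pseudodifferential calculus}

We refer to \cite{Zw}. Our symbols are smooth and supported in $\{1/2\leq E\leq2\}$, and $\Op$ is a semiclassical quantization for which real symbols give self-adjoint operators. We fix $N$ large enough, depending on $n$. In operator norm on $L^2$, we have $\Op(a)=\CO(\|a\|_{C^N})$ and
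\[
\Op(a)\Op(a')-\Op(aa'),\quad\tfrac ih[\Op(a),\Op(a')]-\Op(\{a,a'\})\ =\ \CO\big(h\|a\|_{C^N}\|a'\|_{C^N}\big).
\]
For each $k$, $\|a\circ\varphi_t\|_{C^k}\leq C_ke^{C_k|t|}\|a\|_{C^k}$. Differentiating $U(-t')\Op(a\circ\varphi_{t-t'})U(t')$ in $t'$ gives Egorov's theorem in the form
\begin{equation}\label{egorov}
\|U(-t)\Op(a)U(t)-\Op(a\circ\varphi_t)\|\leq Che^{C|t|}\|a\|_{C^N},\qquad t\in\R .
\end{equation}

\subsection{Oscillatory integral operators}

For $r$ small, a phase satisfying \eqref{phi} is of Carleson--Sj\"olin type. The theorems of H\"ormander and Stein (see \cite[Chapter 2]{SoB}) give, for the operator \eqref{T},
\begin{equation}\label{stein}
\sup_s\|\CT F(\cdot,s)\|_{L^2_x}\leq C\|F\|,\qquad\|\CT F\|_{L^{p_c}}\leq Ch^{-1/p_c}\|F\| .
\end{equation}
The same holds with any smooth amplitude having the same support, the constant being controlled by finitely many of its derivatives. By stationary phase, the kernel of $\CT\CT^*$ satisfies
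\begin{equation}\label{disp}
|\CT\CT^*(x,s,x',s')|\leq C(h|s-s'|)^{-d/2}.
\end{equation}

The following statement is a special case of Lee's bilinear estimate \cite[Theorem 1.1]{Le}. The uniformity in the phase is the form in which it is used, after parabolic rescaling, in \cite{Le} and \cite{BS15}. For $n=2$ it reduces to H\"ormander's $L^2$ theorem.

\begin{Th}\label{lee}\sl
There is $\varepsilon_0>0$ such that the following holds. Let $\phi(X,S,V)$ be real and smooth on $[-2,2]^n\times[-7,7]^d$, and $\varepsilon_0$-close in $C^3$ to $X\cdot V-S|V|^2/2$. Let $G_1,G_2\in L^2$ have supports in $[-6,6]^d$, at distance at least $1/2$. Then, for $q=\frac{n+2}n$, $\varepsilon>0$ and $\mu\geq1$,
\[
\Big\|\int e^{i\mu\phi}G_1\,dV\int e^{i\mu\phi}G_2\,dV\Big\|_{L^q([0,1]^n)}\leq C_\varepsilon\mu^{\varepsilon-n/q}\|G_1\|\|G_2\| .
\]
The constant is uniform for $\phi$ in a bounded subset of $C^\infty$.
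\end{Th}

For $r\leq\mu\leq1$ the same estimate is trivial.

\subsection{Estimates for spectral clusters}

Bak and Seeger \cite{BaS} have proved that $\Pi_{\lambda,1}$ maps $L^2$ to the Lorentz space $L^{p_c,2}$ with norm $\CO(\lambda^{1/p_c})$. As in \cite{So17,BS19}, we use the consequence
\begin{equation}\label{lorentz}
\|u\|_{L^{p_c}}^{p_c}\leq C\|u\|_{L^{p_c,2}}^2\|u\|_{L^{p_c,\infty}}^{p_c-2}\leq C\lambda^{2/p_c}\|u\|^2\|u\|_{L^{p_c,\infty}}^{p_c-2},\qquad u=\Pi_{\lambda,1}u .
\end{equation}
For such $u$, Bernstein's inequality reads
\begin{equation}\label{bernstein}
\|u\|_{L^{p_2}}\leq C\lambda^{n(1/p_1-1/p_2)}\|u\|_{L^{p_1}},\qquad1\leq p_1\leq p_2\leq\infty .
\end{equation}
Lastly, for $2\leq p\leq p_c$ and any $u\in H^2(M)$,
\begin{equation}\label{qm}
\|u\|_{L^p}\leq C\lambda^{\sigma(p)}\big(\|u\|+\lambda^{-1}\|(\Delta_g+\lambda^2)u\|\big).
\end{equation}
This follows from \eqref{sogge} and the Cauchy--Schwarz inequality over unit spectral intervals, since $\sum_{k\geq1}k^{2\sigma(p)}(1+|k^2-\lambda^2|/\lambda)^{-2}\leq C\lambda^{2\sigma(p)}$.

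\end{document}
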